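\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks

\begin{document}

\title[A hyperfinite J\'onsson factor]{A hyperfinite II$_1$ factor whose proper \\ irreducible subfactors are separable}
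\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, under the continuum hypothesis, there is a hyperfinite II$_1$ factor $M$ of density character $\aleph_1$ all of whose proper irreducible subfactors are separable. More precisely, each von Neumann subalgebra of $M$ is the direct sum of a separable algebra and of the commutant of an atomic algebra in a corner of $M$. This answers, under that hypothesis, the II$_1$ factor version of Kurosh's problem on J\'onsson groups. Although amenable, $M$ is prime, has no Cartan subalgebra, and has only separable MASAs.
\end{abstract}

\maketitle

\section{Introduction}

There is only one separable hyperfinite II$_1$ factor $R$ \cite{MvN43}, and it is rich in subalgebras: it has Cartan subalgebras, tensor product decompositions, and irreducible subfactors of finite and of infinite index. Much less is known about the subalgebras that a non-separable II$_1$ factor, hyperfinite or not, is bound to contain.

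The first examples with few large subalgebras came from free groups. Popa showed in \cite{Po83} that if $J$ is uncountable, then the MASAs of $L\mathbb F_J$ are separable, and $L\mathbb F_J$ is prime and has no Cartan subalgebra. These factors are not amenable, and they have many non-separable irreducible subfactors.

On the amenable side, there are $2^\kappa$ hyperfinite II$_1$ factors of each uncountable density character $\kappa$ \cite{FK15}. Using a weak form of the continuum hypothesis (CH), Farah, Hathaway, Katsura and Tikuisis found one that does not absorb $R$ tensorially \cite{FHKT14}. Using Jensen's diamond principle, which is stronger than CH, Farah and Hirshberg constructed one with no outer automorphisms, no anti-automorphisms and trivial fundamental group \cite{FH}. These theorems concern central sequences and symmetries. They do not describe the subalgebras of the factors involved.

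For groups, the extreme question of this kind is Kurosh's problem: is there an uncountable group all of whose proper subgroups are countable? Such groups, called J\'onsson groups of size $\aleph_1$, were constructed by Shelah with small cancellation theory \cite{Sh80}. This does not answer the corresponding question for factors, since subfactors of a group factor need not come from subgroups.

To formulate that question, note that some large subalgebras cannot be avoided. Any II$_1$ factor $M$ contains block diagonal algebras such as $pMp\oplus(1-p)M(1-p)$, and commutants of matrix subalgebras. Together these make up the relative commutants of atomic subalgebras. So Kurosh's problem takes the following form: {\it is there a non-separable II$_1$ factor all of whose proper irreducible subfactors are separable?} We have not found it addressed in the literature. In this note we give a positive answer under CH. The example is hyperfinite, and apart from separable summands it has no subalgebras other than the unavoidable ones.

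\begin{thm}\label{main}
Assume CH. There is a hyperfinite II$_1$ factor $M$ of density character $\aleph_1$ with the following properties.
\begin{enumerate}
\item Every von Neumann subalgebra $N\subset M$ has a central projection $z$ such that $N(1-z)$ is separable, $(N'\cap M)z$ is atomic, and
\[Nz=\big((N'\cap M)z\big)'\cap zMz.\]
In particular, every irreducible subfactor $N\neq M$ is separable, hence isomorphic to $R$.
\item The normalizer of every diffuse separable von Neumann subalgebra of $M$ is separable.
\end{enumerate}
\end{thm}

Subalgebras are unital von Neumann subalgebras, unless stated otherwise. Separability and density character refer to the norm $\|x\|_2=\tau(x^*x)^{1/2}$. A factor is {\it hyperfinite} if each of its finite subsets can be approximated in this norm by elements of a finite dimensional subalgebra. An {\it atomic} algebra is a direct sum of matrix algebras, and $N\subset M$ is {\it irreducible} if $N'\cap M=\C$. We write $(B)_1$ for the unit ball of $B$ and $E_B$ for the trace preserving conditional expectation onto $B$.

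Property (2) is the strong solidity of \cite{OP10}, with ``separable'' in place of ``amenable''. The theorem has the following consequences. We know of no earlier hyperfinite example for (a), while (b) recovers from CH two of the three conclusions of \cite{FH}.

\begin{cor}\label{cor}
Let $M$ be as in Theorem \ref{main}.
\begin{enumerate}
\item[(a)] All abelian subalgebras of $M$ are separable, and $M$ is prime and has no Cartan subalgebra.
\item[(b)] If $p,q\in M$ are non-zero projections, then any normal unital embedding $\varphi:pMp\to qMq$ has the form $\varphi(x)=\sum_{k=1}^n v_kxv_k^*$, with $v_k\in M$ and $v_k^*v_l=\delta_{kl}p$. In particular $M$ has no outer automorphisms and has trivial fundamental group.
\end{enumerate}
\end{cor}

We obtain $M$ as the union of a chain $(M_\gamma)_{\gamma<\omega_1}$ of copies of $R$, with $M_{\gamma+1}=M_\gamma\rtimes\Z/2\Z$. Transfinite towers of this kind go back to Akemann and Weaver \cite{AW04}, and are also used in \cite{FH}. The main point is the choice of the involutions. A subalgebra $N\subset M$ forms a commuting square with many of the $M_\alpha$. We show that for a generic involution, such a commuting square cannot grow through the crossed product unless $N\cap M_\alpha$ is locally as large as its commutant permits. The idea of building an object step by step so that the left action of one algebra and the right action of another generate a large algebra is Popa's \cite{Po21}. The averaging over a unitary group in Lemma \ref{generic} is the ``twirling'' of quantum information theory \cite{We89}. We will also use Connes' theorem that every separable injective II$_1$ factor is isomorphic to $R$ \cite{Co76}.

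The first three lemmas concern separable algebras and do not use CH. Fix subfactors $D_1\subset D_2\subset\dots\subset R$ with $D_r\cong M_{2^r}(\C)$. Let $M_0=\overline{\bigotimes}_{i\in\N}R$, and let $\pi_i:R\to M_0$ be the embedding as the $i$-th tensor factor. An infinite set $I\subset\N$ is said to be {\it central} in a tracial von Neumann algebra $P\supset M_0$ if
\[\lim_{i\in I}\|[\pi_i(c),x]\|_2=0\qquad\text{for all } x\in P \text{ and } c\in\textstyle\bigcup_rD_r.\]

Up to the end of the proof of Lemma \ref{generic}, we fix a separable hyperfinite II$_1$ factor $P\supset M_0$, a set $I$ that is central in $P$, and subalgebras $S\subset T\subset P$, with $S$ diffuse and $M_0\subset T$. We put
\[Y=(S'\cap P)'\cap P,\qquad d(x)=\|x-E_S(x)\|_2\quad(x\in P).\]
For $v\in(T)_1$ we define, using the Haar probability measure,
\[\kappa_{r,i}(v)=\int_{\cU(D_r)}d(\pi_i(c)v)^2\,dc,\qquad \kappa(v)=\liminf_{r\to\infty}\ \liminf_{i\in I}\ \kappa_{r,i}(v).\]
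The function $\kappa$ is Lipschitz for $\|\cdot\|_2$ on $(T)_1$.

\begin{lem}\label{kappa}
If $v\in T$ is a partial isometry and $\kappa(v)=0$, then $v\in S$. If $S$ is abelian, $f\in T$ is a projection and $\kappa(f)=0$, then $f=0$.
\end{lem}

\begin{proof}
For contractions $x,x'$ we have $d(x^*)=d(x)$ and $d(xx')\le d(x)+d(x')$. Fix $r$. As $i\to\infty$ in $I$, and uniformly in $c,c'\in\cU(D_r)$,
\[\big(\pi_i(c)v\big)\big(\pi_i(c')v\big)^*\big(\pi_i(c'c^*)v\big)=\pi_i(c)vv^*\pi_i(c)^*v\longrightarrow v\quad\text{in }\|\cdot\|_2.\]
If $c,c'$ are independent and Haar distributed, then $c'c^*$ is Haar distributed too. Integrating, we get $d(v)^2\le 9\liminf_i\kappa_{r,i}(v)$. This proves the first assertion.

If $S$ is abelian, then $\|[x,x']\|_2\le2d(x)+2d(x')$ for all contractions $x,x'$. Since $P$ is a factor, $\pi_i(c)$ tends weakly to $\tau(c)$ along $I$, for every $c\in D_r$. Hence $\|[\pi_i(c)f,\pi_i(c')f]\|_2^2\to\tau(f)\|[c,c']\|_2^2$. The mean of $\|[c,c']\|_2^2$ is $2-2\cdot4^{-r}\ge1$. So $\tau(f)\le16\liminf_i\kappa_{r,i}(f)$, which proves the second assertion.
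\end{proof}

For a tensor $\Phi=\sum_ja_j\otimes b_j^{\op}$ we write $\Phi\cdot x=\sum_ja_jxb_j$. The next lemma says that left multiplication by $S$, together with right multiplication by the commutant of a matrix algebra, recovers left multiplication by $Y$.

\begin{lem}\label{approx}
Let $A\subset P$ be a finite dimensional subfactor, and let $B_1\subset B_2\subset\dots$ be subfactors with $B_r\cong M_{2^r}(\C)$ that generate $B_\infty=A'\cap P$. For any $y\in(Y)_1$ and $\eps>0$, there are $r$ and a contraction $\Phi\in S\otimes B_r^{\op}$ such that
\[\|\Phi\cdot x-yx\|_2\le\eps\|x\|_2\quad\text{for all }x\in A,\qquad\quad \|(\id\otimes\tau)(\Phi)\|_2\le\eps.\]
If $y=1$, then $\Phi$ can be taken positive.
\end{lem}

\begin{proof}
On $L^2P$, the commutant of the right action of $B_\infty$ is generated by the left action of $P$ and the right action of $A$, and is isomorphic to $P\otimes A^{\op}$. Inside it, the commutant of the left action of $S$ is $(S'\cap P)\otimes A^{\op}$. The operator $L_y$ of left multiplication by $y$ commutes with this algebra. So $L_y$ lies in the von Neumann algebra generated by the left action of $S$ and the right action of $B_\infty$.

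Let $\rho$ be the representation of the algebraic tensor product $S\odot B_\infty^{\op}$ on $L^2P\oplus(L^2S\otimes L^2B_\infty)$, and let $\mathcal N$ be the von Neumann algebra that it generates. By the above, there is a contraction $L\in\mathcal N$ whose restriction to $L^2P$ is $L_y$. If $y=1$ we take $L=1$.

Since $S$ is diffuse, there is a finite partition of unity by projections $p_j\in S$ with $\tau(p_j)\dim A<\eps^2/4$. Let $\bar p_j$ be the projection onto the closed span of $Ap_jL^2P$. Then $\bar p_j\in B_\infty$, $\bar p_j\ge p_j$ and $\tau(\bar p_j)\le\tau(p_j)\dim A$. The projection $\Pi=\sum_jp_j\otimes\bar p_j^{\,\op}$ thus satisfies
\[\Pi\cdot x=\sum_jp_j\bar p_jx=x\quad(x\in A),\qquad\quad \|\rho(\Pi)(1\otimes1)\|<\eps/2.\]
By Kaplansky's density theorem, $L\rho(\Pi)$ is a strong limit of contractions in $\bigcup_r\rho(S\otimes B_r^{\op})$, which can be taken positive if $L=1$. The representation $\rho$ is faithful, hence isometric, on each $S\otimes B_r^{\op}$, and $\|(\id\otimes\tau)(\Phi)\|_2\le\|\rho(\Phi)(1\otimes1)\|$. So any good enough approximation gives the required $\Phi$.
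\end{proof}

We will express commuting square conditions through functionals on the C$^*$-algebra $\cA=S\otimes_{\max}T^{\op}$. If $\xi,\xi'$ belong to a tracial von Neumann algebra containing $T$, we define $\omega_{\xi,\xi'}\in\cA^*$ by
\[\omega_{\xi,\xi'}(a\otimes t^{\op})=\tau(\xi'^*a\xi t),\]
and put $\omega_\xi=\omega_{\xi,\xi}\geq 0$. Note that $\|\omega_{\xi,\xi'}\|\le\|\xi\|_2\|\xi'\|_2$. Let $\cE:\cA\to\cA$ be the unital completely positive map $a\otimes t^{\op}\mapsto a\otimes E_S(t)^{\op}$. We call $\xi$ {\it compatible} with $S\subset T$ if $\omega_\xi=\omega_\xi\circ\cE$, or equivalently if $E_T(\xi^*S\xi)\subset S$. Recall that two positive functionals are {\it orthogonal}, written $\omega\perp\psi$, if $\|\omega-\psi\|=\omega(1)+\psi(1)$, and that this holds iff their support projections in $\cA^{**}$ are orthogonal (see Section III.4 in \cite{Ta79}).

Equip $\Aut(P)$ with its Polish topology of pointwise convergence in $\|\cdot\|_2$. Let $\cX$ be the closure of the set of all $\Ad w$, with $w\in P$ a self-adjoint unitary. Each $\theta\in\cX$ satisfies $\theta^2=\id$. We write $P\rtimes_\theta\Z/2\Z=P+Pu$, where $u$ is the canonical self-adjoint unitary implementing $\theta$.

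\begin{lem}\label{generic}
The automorphisms $\theta\in\cX$ with the following three properties form a comeager set.
\begin{enumerate}
\item[(i)] Some infinite subset of $I$ is central in $P\rtimes_\theta\Z/2\Z$.
\item[(ii)] $\omega_\xi\perp\omega_\eta\circ\cE$ for all $\xi\in Pu$ and $\eta\in P$.
\item[(iii)] For all $v\in(T)_1$ and all finite families $\xi_k,\xi_k'\in Pu$, $y_k\in(Y)_1$,
\[\kappa(v)\le\sum_k\|\omega_{\xi_k,\xi'_k}-\omega_{\xi_k,\xi'_k}\circ\cE\|+2\Big\|v^*-\sum_k\xi_k'^*y_k\xi_k\Big\|_2.\]
\end{enumerate}
\end{lem}

\begin{proof}
For each $n$, consider the set of $\theta$ for which there is $i\in I$, $i\ge n$, with $\|\theta(\pi_i(c))-\pi_i(c)\|_2<1/n$ for all $c\in(D_n)_1$. This set is open, and it contains all inner automorphisms in $\cX$. Any $\theta$ in the intersection of these dense open sets satisfies (i).

For $x,x'\in P$ write $\omega^\theta_{x,x'}=\omega_{xu,x'u}$ and $\omega^\theta_x=\omega_{xu}$. We have
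\[\omega^\theta_{x,x'}(a\otimes t^{\op})=\tau(x'^*ax\,\theta(t)),\qquad (x'u)^*y(xu)=\theta(x'^*yx).\]
So the following functions are lower semicontinuous on $\cX$:
\begin{align*}
F(\theta)&=\|\omega^\theta_x-\omega_\eta\circ\cE\|,\\
G(\theta)&=\sum_k\|\omega^\theta_{x_k,x_k'}-\omega^\theta_{x_k,x'_k}\circ\cE\|+2\|v^*-\theta(h)\|_2,\quad\text{where } h=\sum_kx_k'^*y_kx_k.
\end{align*}
Conditions (ii) and (iii) say that $F(\theta)\ge\|x\|_2^2+\|\eta\|_2^2$ and $G(\theta)\ge\kappa(v)$ for all choices of the data $x,\eta,x_k,x_k',y_k,v$. These inequalities pass to bounded $\|\cdot\|_2$-limits of the data. Fix an increasing sequence of finite dimensional subfactors $A_n$ generating $P$. It is then enough to consider countably many choices of data, all with $x,x_k,x'_k\in\bigcup_nA_n$.

Fix such data. By Baire's theorem, it suffices to show that every non-empty open set $V\subset\cX$ satisfies
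\begin{equation}\label{goal}
\sup_VF\ge\|x\|_2^2+\|\eta\|_2^2,\qquad\sup_VG\ge\kappa(v).
\end{equation}
Indeed, the open sets where $F$ or $G$ exceeds the required bound minus $1/n$ are then dense.

Fix $V$ and $\eps>0$. Self-adjoint unitaries of $P$ are limits of self-adjoint unitaries of $\bigcup_nA_n$. So we can find $A=A_n$ and a self-adjoint unitary $w\in A$ such that every $\theta\in\cX$ that agrees with $\Ad w$ on $A$ belongs to $V$. Taking $n$ large, we may also assume that $x,x_k,x_k'\in A$ and that $\|h-E_A(h)\|_2<\eps$. Choose $(B_r)_r$ as in Lemma \ref{approx}.

We now perturb $\Ad w$ so that it exchanges $B_r$ with a randomly rotated copy of $B_r$ lying almost inside $T$. Given $r$, put $B=B_r$ and $m=2^r$, and identify $B$ with $D_r$. For $i\in I$ this gives embeddings $\pi_i:B\to T$. As $I$ is central, $\pi_i(B)$ is asymptotically contained in the II$_1$ factor $(A\vee B)'\cap P$. Approximate matrix units in a II$_1$ factor are close to exact ones. So there are unital embeddings $\pi_i':B\to(A\vee B)'\cap P$ with $\sup_{b\in(B)_1}\|\pi_i'(b)-\pi_i(b)\|_2\to0$ along $I$.

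For $g\in\cU(B)$, let $s_g\in B\vee\pi'_i(B)\cong B\otimes B$ be the flip unitary that exchanges $b$ and $\pi'_i(gbg^*)$, for all $b\in B$. It is self-adjoint and commutes with $A$. Hence $\theta_g=\Ad(ws_g)$ belongs to $V$, and
\begin{equation}\label{swap}
\theta_g(ab)=waw\,\pi_i'(gbg^*),\qquad\theta_g(\pi'_i(gbg^*))=b\qquad(a\in A,\ b\in B).
\end{equation}

Let $y\in(Y)_1$, and let $\Phi=\sum_ja_j\otimes b_j^{\op}$ be given by Lemma \ref{approx} for $A$, $y$ and $\eps$. Put $\bar a=\sum_j\tau(b_j)a_j$, so that $\|\bar a\|_2\le\eps$. For $r$ large enough that $B$ contains the $b_j$, and for $v\in(T)_1$, define
\[\Phi_{g,v}=\sum_ja_j\otimes\big(\pi_i(gb_jg^*)v\big)^{\op}\in(\cA)_1,\qquad\lambda=\int_{\cU(B)}\pi_i(c)^*E_S(\pi_i(c)v)\,dc\in(T)_1.\]
Below, $\Phi$ stays fixed. We write $o(1)$ for any quantity that tends to $0$, uniformly in $g$, when we first let $i\to\infty$ in $I$ and then let $r\to\infty$.

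\smallskip
{\bf Claim.} For all $x,x'\in A$ we have
\begin{align}
\Big|\omega^{\theta_g}_{x,x'}(\Phi_{g,v})-\tau\big(\theta_g(x'^*yx)v\big)\Big|&\le\eps\|x\|\|x'\|+o(1),\label{c1}\\
\Big|\int\omega^{\theta_g}_{x,x'}\big(\cE(\Phi_{g,v})\big)\,dg-\tau\big(wE_A(x'^*yx)w\,\lambda\big)\Big|&\le3\eps\|x\|\|x'\|+o(1).\label{c2}
\end{align}

By \eqref{swap}, $\omega^{\theta_g}_{x,x'}(\Phi_{g,v})=\tau(x'^*(\Phi\cdot x)\theta_g(v))+o(1)$. Since $\|\Phi\cdot x-yx\|_2\le\eps\|x\|_2$, this gives \eqref{c1}.

For \eqref{c2} we use the following identity, valid for $b',b\in B$:
\[\int gb'g^*\otimes gbg^*\,dg=\tau(b')\tau(b)\,1\otimes1+\big(\tau(b'b)-\tau(b')\tau(b)\big)\frac{m^2\int c^*\otimes c\,dc-1\otimes1}{m^2-1}.\]
To check it, note that both sides commute with all $g\otimes g$, so they lie in the span of $1\otimes 1$ and the flip. They also agree under the two functionals $b_1\otimes b_2\mapsto\tau(b_1)\tau(b_2)$ and $b_1\otimes b_2\mapsto\tau(b_1b_2)$, which separate the points of that span. Applying the linear map $b_1\otimes b_2\mapsto\pi_i(b_1)E_S(\pi_i(b_2)v)$ to the identity, we obtain
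\begin{equation}\label{twirl}
\int\pi_i(gb'g^*)E_S\big(\pi_i(gbg^*)v\big)\,dg=\tau(b'b)\lambda'+\tau(b')\tau(b)\big(E_S(v)-\lambda'\big),
\end{equation}
where $\lambda'=(m^2\lambda-E_S(v))/(m^2-1)$. Note that $\|\lambda'-\lambda\|\le2/(m^2-1)$. Put
\[\mu=wE_A(\lambda')w,\qquad\mu'=wE_A(E_S(v)-\lambda')w.\]

Let $t\in A\vee B$ and $b\in B$. Write $t$ as a sum of products $ab'$ with $a\in A$, $b'\in B$, and use \eqref{swap} and \eqref{twirl} on each term. This gives
\[\int\tau\Big(\theta_g(t)\,E_S\big(\pi_i(gbg^*)v\big)\Big)\,dg=\tau(tb\mu)+\tau(b)\tau(t\mu'),\]
up to an error that comes from replacing $\pi_i'$ by $\pi_i$ and that tends to $0$ along $I$ for fixed $r$. We apply this with $b=b_j$ and $t=x'^*E_{A\vee B}(a_j)x$, and sum over $j$. As $\|a_j-E_{A\vee B}(a_j)\|_2\to0$ when $r\to\infty$, and as $\mu$ commutes with the $b_j$, we get
\[\int\omega^{\theta_g}_{x,x'}\big(\cE(\Phi_{g,v})\big)\,dg=\tau\big(x'^*(\Phi\cdot x)\mu\big)+\tau(x'^*\bar ax\mu')+o(1).\]
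Here we may replace $\lambda'$ by $\lambda$ in $\mu$ and $\mu'$, at the cost of another $o(1)$. Then $\|\mu\|\le1$ and $\|\mu'\|\le2$. The first term is within $\eps\|x\|\|x'\|$ of $\tau(x'^*yx\mu)=\tau(wE_A(x'^*yx)w\lambda)$, and the second is at most $2\eps\|x\|\|x'\|$ in absolute value. This proves the claim.

\smallskip
To estimate $F$, take $y=v=1$ and $\Phi$ positive, so that $0\le\Phi_{g,1}\le1$. By \eqref{c1}, for every $g$ we have $\omega_x^{\theta_g}(\Phi_{g,1})\ge\|x\|_2^2-\eps\|x\|^2-o(1)$. On the other hand $\int\Phi_{g,1}\,dg=\bar a\otimes1$, so some $g$ satisfies
\[\omega_\eta(\cE(\Phi_{g,1}))\le\tau(\eta^*\bar a\eta)\le\eps\|\eta\|^2.\]
Evaluating $\omega^{\theta_g}_x-\omega_\eta\circ\cE$ at the contraction $2\Phi_{g,1}-1$, we find
\[F(\theta_g)\ge\|x\|_2^2+\|\eta\|_2^2-2\eps(\|x\|^2+\|\eta\|^2)-o(1).\]

To estimate $G$, let $\Phi^k$ be given by Lemma \ref{approx} for $y_k$, and use the same $r$, $i$ and $g$ for all $k$. Put $C=\sum_k\|x_k\|\|x'_k\|$ and
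\[\Delta_g=\sum_k\big(\omega^{\theta_g}_{x_k,x'_k}-\omega^{\theta_g}_{x_k,x'_k}\circ\cE\big)(\Phi^k_{g,v}),\qquad h_0=wE_A(h)w.\]
We have $\|h_0-\theta_g(h)\|_2<\eps$ for all $g$. So the claim gives
\[\Big|\int\Delta_g\,dg-\tau\big(h_0(v-\lambda)\big)\Big|\le(4C+1)\eps+o(1).\]
By the definition of $\lambda$,
\[\tau\big(v^*(v-\lambda)\big)=\int\Big(\|\pi_i(c)v\|_2^2-\|E_S(\pi_i(c)v)\|_2^2\Big)dc=\kappa_{r,i}(v).\]
Also $|\tau((h_0-v^*)(v-\lambda))|\le2\|v^*-\theta_g(h)\|_2+2\eps$ for all $g$. Choosing $g$ with $|\Delta_g|\ge|\int\Delta_{g'}\,dg'|$, we conclude that
\[G(\theta_g)\ge|\Delta_g|+2\|v^*-\theta_g(h)\|_2\ge\kappa_{r,i}(v)-(4C+3)\eps-o(1).\]
Since $\theta_g\in V$ and $\eps$ is arbitrary, both inequalities in \eqref{goal} follow.
\end{proof}

Note that (ii) forces $\theta$ to be outer. Otherwise $Pu$ would contain a unitary $\xi$ commuting with $P$, and we would have $\omega_\xi=\omega_1=\omega_1\circ\cE$. So $P\rtimes_\theta\Z/2\Z$ is again a separable hyperfinite II$_1$ factor.

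We can now construct $M$, and from here on we assume CH. By recursion on $\gamma<\omega_1$ we define an increasing chain of separable hyperfinite II$_1$ factors $M_\gamma$, together with sets $I_\gamma$ that are central in $M_\gamma$ and decrease modulo finite sets. We start with $M_0$ and $I_0=\N$. As soon as $M_\alpha$ is defined, we use CH to list its diffuse subalgebras as $(S_{\alpha,\nu})_{\nu<\omega_1}$.

At a limit ordinal $\gamma$, we let $M_\gamma$ be the tracial completion of $\bigcup_{\alpha<\gamma}M_\alpha$. We let $I_\gamma$ be an infinite set that is contained, up to finitely many elements, in each $I_\alpha$, $\alpha<\gamma$. Given $M_\gamma$ and $I_\gamma$, we apply Lemma \ref{generic} with $P=M_\gamma$ and $I=I_\gamma$ to the countably many pairs
\[(S,T)=(S_{\alpha,\nu},M_\alpha),\qquad\alpha,\nu\le\gamma.\]
We say that these pairs are {\it treated at stage $\gamma$}. Choose $\theta_\gamma$ satisfying (i)--(iii) for all of them. Put $M_{\gamma+1}=M_\gamma\rtimes_{\theta_\gamma}\Z/2\Z=M_\gamma+M_\gamma u_\gamma$, and let $I_{\gamma+1}\subset I_\gamma$ be given by (i).

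Finally let $M=\bigcup_{\gamma<\omega_1}M_\gamma$. Every sequence in $M$ lies in some $M_\gamma$. So $M$ is a hyperfinite II$_1$ factor of density character $\aleph_1$, and its separable subsets are exactly those contained in some $M_\gamma$. Any pair $(S,M_\alpha)$ with $S\subset M_\alpha$ diffuse is treated at all stages from some point on. For $x\in M$ we put
\[x_\gamma=E_{M_{\gamma+1}}(x)-E_{M_\gamma}(x)\in M_\gamma u_\gamma.\]
Then $x\mapsto x_\gamma$ is $M_\gamma$-bimodular, and $x=E_{M_\beta}(x)+\sum_{\gamma\ge\beta}x_\gamma$ in $L^2M$ for every $\beta$.

An element of $M$ may have infinitely many non-zero components $x_\gamma$, while Lemma \ref{generic} deals with one stage at a time. Property (ii) allows us to separate the components.

\begin{lem}\label{levels}
Suppose that $(S,T)$ is treated at all stages $\gamma\ge\beta$. Then $S'\cap M\subset M_\beta$. If $x\in M$ is compatible with $S\subset T$, then so is $x_\gamma$ for every $\gamma\ge\beta$.
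\end{lem}

\begin{proof}
Let $x\in S'\cap M$ and $\gamma\ge\beta$. Then $x_\gamma$ and $k=E_T(x_\gamma^*x_\gamma)$ commute with $S$. So $\omega_{x_\gamma}=\omega_{k^{1/2}}\le\|k\|\,\omega_1$. But $\omega_{x_\gamma}$ is orthogonal to $\omega_1\circ\cE=\omega_1$ by (ii). Hence $x_\gamma=0$, and $x\in M_\beta$.

Now let $x$ be compatible, let $\gamma\ge\beta$, and put $\eta=E_{M_\gamma}(x)$ and $\psi=\omega_\eta\circ\cE$. The vectors $\eta$ and $x_\nu$, $\nu\ge\gamma$, lie in mutually orthogonal $T$-subbimodules of $L^2M$. Thus $\omega_\eta\le\omega_x$ and
\[\psi\le\omega_x\circ\cE=\omega_x=\omega_\eta+\sum_{\nu\ge\gamma}\omega_{x_\nu}.\]
Let $s\in\cA^{**}$ be the support of $\psi$. By (ii) at stage $\nu$, we have $\omega_{x_\nu}(s)=0$ for all $\nu\ge\gamma$. Therefore $\psi\le\omega_\eta(s\cdot s)$. In particular
\[\psi(1)\le\omega_\eta(s)\le\omega_\eta(1)=\psi(1).\]
So $\omega_\eta$ is supported by $s$, and $\psi\le\omega_\eta$. These two functionals have the same value at $1$, so they are equal. This shows that $E_{M_\gamma}(x)$ is compatible for all $\gamma\ge\beta$. As $\omega_{x_\gamma}=\omega_{E_{M_{\gamma+1}}(x)}-\omega_{E_{M_\gamma}(x)}$, the element $x_\gamma$ is compatible as well.
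\end{proof}

In particular, {\it every diffuse subalgebra of $M$ has separable relative commutant}, since it contains a diffuse separable subalgebra. We now use (iii) to draw consequences from a non-zero compatible component.

\begin{lem}\label{fill}
Suppose that $(S,T)$ is treated at stage $\gamma$ and that $Q=S'\cap M$ is contained in $T$. Let $\cK\subset M_\gamma u_\gamma$ be a right $S$-submodule consisting of compatible elements. Assume that there is $\sigma\in\Aut(Q)$ with $\xi q=\sigma(q)\xi$ for all $\xi\in\cK$ and $q\in Q$. Let $f$ be the supremum of the right supports of the elements of $\cK$. Then $f$ is a central projection of $Q$, and $f(Q'\cap T)\subset S$. If $S$ is abelian, then $f=0$.
\end{lem}

\begin{proof}
At stage $\gamma$ we have $Y=Q'\cap M_\gamma$. For $\xi,\xi'\in\cK$, the assumption on $\sigma$ gives $\xi^*\xi\in Y$ and $\xi'Y\xi^*\subset Y$. So $f\in Y$. Since $\cK$ is invariant under right multiplication by $\cU(S)$, the projection $f$ commutes with $S$. Thus $f$ lies in the center of $Q$.

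Choose $\xi_n\in\cK$ such that $k=\sum_n\xi_n^*\xi_n$ converges in norm and has support $f$. Let $J$ be the linear span of the elements $\xi'^*y\xi$, with $\xi,\xi'\in\cK$ and $y\in Y$. For $y\in Y$, the element
\[kyk=\sum_{n,l}\xi_n^*(\xi_ny\xi_l^*)\xi_l\]
lies in the norm closure of $J$. Since $kYk$ is $\|\cdot\|_2$-dense in $fYf=fY$, the $\|\cdot\|_2$-closure of $J$ contains $fY$.

By polarization, $\omega_{\xi,\xi'}=\omega_{\xi,\xi'}\circ\cE$ for all $\xi,\xi'\in\cK$. So (iii) shows that $\kappa(v)=0$ for every contraction $v\in f(Q'\cap T)$. We conclude by applying Lemma \ref{kappa} to the unitaries of the algebra $f(Q'\cap T)$, and to $f$ itself when $S$ is abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) Let $N\subset M$ be a subalgebra, and let $1-z$ be the largest central projection of $N$ such that $N(1-z)$ is separable. It exists because orthogonal families of non-zero projections in $M$ are countable. The atomic summand of $N$ is separable. Replacing it by a diffuse separable algebra with the same unit does not change $z$, $Nz$ or $(N'\cap M)z$. So we may assume that $N$ is diffuse. Put $Q=N'\cap M$.

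Take a diffuse separable subalgebra $S_0\subset N$. The Hilbert space $L^2(S_0'\cap M)$ is separable, and $L^2Q$ is the intersection of its closed subspaces $\{\xi:a\xi=\xi a\}$, $a\in N$. Countably many of these subspaces have the same intersection. So, after enlarging $S_0$, we may assume that $S_0'\cap M=Q$.

There are arbitrarily large $\alpha<\omega_1$ such that
\begin{equation}\label{club}
S_0\cup Q\subset M_\alpha,\qquad E_N(M_\alpha)\subset M_\alpha.
\end{equation}
To find one, start with any large enough $\alpha_0$, choose $\alpha_0<\alpha_1<\dots$ with $E_N(M_{\alpha_n})\subset M_{\alpha_{n+1}}$, and take the supremum. Fix such an $\alpha$, and put $T=M_\alpha$ and $S=N\cap T$. Then $S$ is diffuse, $S'\cap M=Q\subset T$, and $E_N(t)=E_S(t)$ for $t\in T$. For $x\in N$, $a\in S$ and $t\in T$ we therefore have
\[\tau(x^*ax\,t)=\tau(x^*ax\,E_N(t))=\tau(x^*ax\,E_S(t)).\]
In other words, every element of $N$ is compatible with $S\subset T$.

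Choose $\beta$ such that $(S,T)$ is treated at all stages $\gamma\ge\beta$. For such $\gamma$, the right $S$-module $\cK_\gamma=\{x_\gamma:x\in N\}$ commutes with $Q$, and it consists of compatible elements by Lemma \ref{levels}. Let $f_\gamma\in Q$ be the supremum of its right supports. Lemma \ref{fill} gives $f_\gamma(Q'\cap T)\subset S$. In particular $f_\gamma$ belongs to $S$ and is central in $N$. Hence $e=\bigvee_{\gamma\ge\beta}f_\gamma$ belongs to $S$, is central in $N$, and satisfies $e(Q'\cap T)\subset N$.

For $x\in N$ and $\gamma\ge\beta$ we have $(x(1-e))_\gamma=x_\gamma(1-e)=0$. So $N(1-e)\subset M_\beta$ is separable, which means that $z\le e$. We have shown that $z(Q'\cap M_\alpha)\subset N$ for every $\alpha$ satisfying \eqref{club}. Since these $\alpha$ are unbounded, it follows that
\[Nz=(Q'\cap M)z=(Qz)'\cap zMz.\]

Let $q\le z$ be a central projection of $Q$ such that $Qq$ is diffuse. By the last formula, $q$ is a central projection of $N$. The algebra $Nq$ commutes with the diffuse subalgebra $Qq\oplus(1-q)M(1-q)$, so it is separable. By the choice of $z$, this forces $q=0$. Thus $Qz$ is atomic.

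If $N$ is irreducible, then $z\in\{0,1\}$, so $N$ is separable or equal to $M$. In the first case $N$ is a II$_1$ subfactor of some $M_\gamma$, and so is isomorphic to $R$.

\smallskip
(2) Let $S\subset M$ be diffuse and separable, and put $Q=S'\cap M$. Take $T=M_\alpha$ containing $S$ and $Q$, and $\beta$ such that $(S,T)$ is treated at all stages $\gamma\ge\beta$. If a unitary $x\in M$ normalizes $S$, then it normalizes $Q$, and all elements of $xS$ are compatible. By Lemma \ref{levels}, for each $\gamma\ge\beta$ we may apply Lemma \ref{fill} to $\cK=x_\gamma S$ and $\sigma=\Ad x$. If $S$ is abelian, this gives $x_\gamma=0$. So $x\in M_\beta$, and (2) holds for abelian $S$.

In general, replacing $S$ by $S\vee Q$ only enlarges the normalizer. So we may assume that $Q$ is the center of $S$. Let $p$ be the unit of the diffuse summand of $Q$, and fix a diffuse abelian separable subalgebra $C$ of $(1-p)M(1-p)$. If $x$ normalizes $S$, then $x$ commutes with $p$, and $xp+1-p$ normalizes $Qp\oplus C$. By the abelian case, there is $\beta_0$, independent of $x$, such that $xp\in M_{\beta_0}$.

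Since $Q$ has at most countably many atoms and no non-zero corner of $M$ is separable, we can choose $T$ above so large that $qTq\not\subset S$ for every atom $q$ of $Q$. We also take $\beta\ge\beta_0$. For $\gamma\ge\beta$, let $f\in Q$ be the projection associated with $x_\gamma S$ in Lemma \ref{fill}. As $x_\gamma p=(xp)_\gamma=0$, we have $f\le1-p$. If $f\ne0$, then $f$ dominates an atom $q$ of $Q$, and $qTq\subset f(Q'\cap T)\subset S$, a contradiction. Hence $x_\gamma=0$ for all $\gamma\ge\beta$, and the normalizer of $S$ is contained in $M_\beta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(a) By Theorem \ref{main}(2), any subalgebra commuting with a diffuse subalgebra is separable. This applies to every MASA, and to both factors in a tensor product decomposition of $M$ into II$_1$ factors. So MASAs are separable and $M$ is prime. Applying (2) to a MASA shows that it is not regular.

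(b) Assume first that $pq=0$, and put $e=p+q$. Apply Theorem \ref{main}(1) to
\[N=\{x+\varphi(x):x\in pMp\}\oplus\C(1-e).\]
The non-separable factor $Ne$ is then the commutant in $eMe$ of the atomic algebra $(N'\cap M)e$, which must therefore be a matrix algebra. This matrix algebra contains $p$ as a minimal projection. Take matrix units $(f_{kl})_{0\le k,l\le n}$ for it, with $f_{00}=p$. They commute with $x+\varphi(x)$, so $\varphi(x)=\sum_{k=1}^nf_{k0}xf_{0k}$.

In general, take matrix units $(e_{st})_{s,t=1,2}$ in $pMp$ with $e_{11}+e_{22}=p$. Since $\tau(e_{11})+\tau(\varphi(e_{11}))\le1$, a unitary conjugate of $\varphi(e_{11})$ is orthogonal to $e_{11}$. So the first case gives partial isometries $v'_k$ that implement $\varphi$ on $e_{11}Me_{11}$. The elements $v_k=\sum_s\varphi(e_{s1})v'_ke_{1s}$ then implement $\varphi$. If $\varphi$ is onto, we must have $n=1$, which gives the last assertion.
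\end{proof}

\begin{rem}
$1^\circ$ We used CH only to list the diffuse subalgebras of each $M_\alpha$ in order type $\omega_1$, so that each stage has countably many Baire category conditions to meet. Shelah's J\'onsson group of size $\aleph_1$ needs no extra axiom \cite{Sh80}. We could not prove Theorem \ref{main} in ZFC, and we do not know whether ZFC alone gives a non-separable II$_1$ factor, hyperfinite or not, whose proper irreducible subfactors are all separable. The involutions in Lemma \ref{generic} depend on $S$ in an essential way, so a different construction seems necessary.

$2^\circ$ The factor $M$ is not isomorphic to $R$, although all of its proper irreducible subfactors are. It is natural to ask whether a {\it separable} II$_1$ factor can have this property. Such a factor would be non-amenable and would play the role of a Tarski monster. Jiang and Wu have recently shown that a non-amenable II$_1$ factor need not contain $L\mathbb F_2$ \cite{JW26}, which removes the most obvious obstruction. Our method does not apply here: it rests on the commuting squares \eqref{club}, which come from the uncountable length of the tower.
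\end{rem}

\end{document}
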